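# Strongly Exponential Lower Bounds for Semidefinite Relaxations via Lossy Reconstructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear and semidefinite programs are the two standard convex relaxations of a constraint satisfaction problem. For Max-3SAT on $N$ variables, improving on the trivial ratio $7/8$ is known to require size $2^{N^{\delta}}$, for a small $\delta>0$, in the linear case, and quasi-polynomial size in the semidefinite case. We prove that both require size $2^{\Omega(N)}$, which is optimal up to the constant in the exponent. The main tool is a reconstruction from which the source is recovered through independent backward channels. We first show that a binary source of nearly full entropy, once subsampled, has such a reconstruction with few non-erased symbols. We then extend the construction to sources whose values are positive semidefinite matrices. The two results turn Sherali–Adams and sum-of-squares lower bounds of linear degree into lower bounds for all linear and semidefinite relaxations, with only a constant-factor increase in the number of variables. They also give explicit bounded-degree graphs on $N$ vertices whose stable set polytopes have linear and semidefinite extension complexity $2^{\Omega(N)}$.

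## I. Introduction

How large a convex program must be to solve a combinatorial problem has been studied since Yannakakis [1] related the question to nonnegative matrix factorization. Fiorini et al. [2] proved the first superpolynomial bounds for general exact linear formulations of the cut, stable set and traveling salesman polytopes. Chan, Lee, Raghavendra and Steurer [3] turned to approximation. They showed that a linear program (LP) for Max-3SAT on $N$ variables needs size $N^{\Omega(\log N/\log\log N)}$ to beat the ratio $7/8$. Kothari, Meka and Raghavendra [4], building on [5], raised this to $2^{N^{\delta}}$ for a small constant $\delta$. For semidefinite programs (SDPs), Lee, Raghavendra and Steurer [6] proved the bound $N^{\Omega(\log N/\log\log N)}$.

To the best of our knowledge these are the strongest bounds for constant-factor approximation, and they are far from the trivial upper bound $2^N$. Each proof plants an instance on $n$ variables, hard for a fixed hierarchy of relaxations, among $N$ variables. Instances that need linear degree in the hierarchies are known [7]–[10], but the transfer to general relaxations takes $N$ much larger than $n$. The true size has therefore remained open. For SDPs, even a bound $2^{N^{\Omega(1)}}$ was missing.

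Our main result closes this gap.

> For every $\epsilon>0$, any LP or SDP relaxation that approximates Max-3SAT within $7/8+\epsilon$, or Max-3XOR within $1/2+\epsilon$, has size $2^{\Omega(N)}$.

The corresponding statement holds for every predicate that supports a pairwise uniform distribution (Theorem 6). We also settle the order of the exponent for stable set polytopes of $N$-vertex graphs. The previous bounds were $2^{\Omega(N/\log N)}$ for LPs, due to Göös, Jain and Watson [11], and $2^{N^{\delta}}$ for SDPs [6]. We obtain $2^{\Omega(N)}$ for both, even for approximation within any constant factor (Theorem 7).

The approach has a parallel in the work of Viswanatha, Akyol and Rose [12] on lossy common information. They impose conditional independence on reconstructions of the sources, and observe that it carries over to the sources when the backward channels are independent. We construct such reconstructions for the factors of an arbitrary factorization, one coordinate at a time. Each step increases a quadratic cost, and discarding the coordinates outside the planted instance pays for the increase.

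We note that common information was used to bound nonnegative rank by Braun and Pokutta [13], and that the two ranks below were interpreted as costs of generating correlation in [14]. The planting argument is that of [3], [6]. The matrices we study are a form of Sherstov's pattern matrices [15], whose analysis also uses the damping of Fourier weight under subsampling. What we add is a way to undo that damping while preserving positivity. We also recall a 2026 announcement by OpenAI of an exponential bound for semidefinite lifts of the perfect matching polytope. We have not been able to consult it and cannot compare methods. We do not use it and make no claim about matchings.

Section II collects definitions and prior results. Sections III and IV treat nonnegative and positive semidefinite factorizations, respectively. Section V derives the lower bounds for relaxations.

## II. Prior Results

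We write $[m]=\{1,\dots,m\}$ and $\chi_T(z)=\prod_{i\in T}z_i$. Logarithms are to base 2. Expectations are uniform unless a distribution is indicated. For a matrix, $\|\cdot\|$ is the Frobenius norm.

### A. Relaxations and Factorizations

A convex set has a *linear lift of size $r$* if it is an affine image of a polyhedron defined by $r$ inequalities and any number of equations. It has a *semidefinite lift of size $r$* if it is an affine image of an affine section of the cone of $r\times r$ real positive semidefinite (PSD) matrices.

Let $\Pi$ be a finite family of Boolean predicates. An instance $\mathcal I$ of Max-$\Pi$ on $N$ variables is a list of constraints, each a predicate of $\Pi$ applied to distinct variables. For $y\in\{\pm1\}^N$, let $\mathcal I(y)$ be the fraction of constraints satisfied, and let $\mathrm{opt}(\mathcal I)=\max_y\mathcal I(y)$.

We use the model of [3], [4], [6]. An LP or SDP *relaxation of size $r$* consists of:

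- a convex set $K$ with a linear or semidefinite lift of size $r$;
- a point $v_y\in K$ for every assignment $y$;
- an affine function $\ell_{\mathcal I}$ for every instance, with $\ell_{\mathcal I}(v_y)=\mathcal I(y)$.

Thus the instance enters only through the objective. The relaxation *achieves $(c,s)$* if $\mathrm{opt}(\mathcal I)\le s$ implies $\sup_K\ell_{\mathcal I}\le c$.

For a nonnegative matrix $M$, $\mathrm{rank}_+(M)$ is the least $r$ such that $M(x,y)=\sum_{k=1}^r a_k(x)f_k(y)$ with all $a_k,f_k\ge0$. Likewise, $\mathrm{rank}_{\rm psd}(M)$ is the least $r$ such that $M(x,y)=\mathrm{tr}(C_xf(y))$ with $r\times r$ PSD matrices $C_x$ and $f(y)$. Diagonal factors show that $\mathrm{rank}_{\rm psd}\le\mathrm{rank}_+$. The following is standard [1], [2], [16], and Appendix A recalls the proof.

**Lemma 1.** *Let $v_y$ be points of $K$, and let $\ell_x$ be affine functions that are nonnegative on $K$. If $K$ has a linear (respectively, semidefinite) lift of size $r$, then the matrix $\ell_x(v_y)$ has nonnegative (respectively, PSD) rank at most $r+1$.*

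### B. The Sherali–Adams and Sum-of-Squares Hierarchies

Let $\tilde E$ be a linear functional on the functions on $\{\pm1\}^n$ of degree at most $d$, with $\tilde E1=1$.

- It is a *Sherali–Adams (SA) pseudo-expectation of degree $d$* if it is nonnegative on every nonnegative function of at most $d$ variables.
- It is a *sum-of-squares (SOS) pseudo-expectation of degree $d=2t$* if $\tilde Ep^2\ge0$ whenever $\deg p\le t$.

We extend $\tilde E$ to all functions by setting $\tilde E\chi_T=0$ for $|T|>d$. In both cases,

$$|\tilde E\chi_T|\le1\quad\text{for all }T.\tag{1}$$

For SA this follows from $1\pm\chi_T\ge0$. For SOS, split $T$ into sets $T_1,T_2$ of size at most $t$ and expand $(\chi_{T_1}\pm\chi_{T_2})^2$. A hierarchy achieves $(c,s)$ at a given degree if $\mathrm{opt}(\mathcal I)\le s$ implies $\tilde E\mathcal I\le c$ for all its pseudo-expectations of that degree.

Call a predicate $\phi$ on $k\ge3$ bits *pairwise uniform* if some distribution on its satisfying assignments has uniform marginals on all pairs of coordinates. Let $\alpha(\phi)$ be the fraction of assignments that satisfy it. In Max-$\phi$, the predicate is applied to literals. The examples 3SAT and 3XOR have $\alpha=7/8$ and $\alpha=1/2$.

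**Fact 1** ([9], [10]; [7], [8] for 3XOR and 3SAT). *Let $\phi$ be pairwise uniform and $\epsilon>0$. There are $\beta,\Delta>0$ such that, for all large $n$, some instance $\mathcal I_0$ of Max-$\phi$ on $n$ variables has at most $\Delta n$ constraints, has $\mathrm{opt}(\mathcal I_0)\le\alpha(\phi)+\epsilon$, and has $\tilde E\mathcal I_0=1$ for an SOS pseudo-expectation of degree $2t$ with $t\ge\beta n$.*

### C. Common Information and Independent Backward Channels

Wyner's common information [17], in its form for $n$ variables [18], is
$$C_W(Z)=\inf I(Z;U),$$
where the infimum is over all $U$ given which $Z_1,\dots,Z_n$ are independent. The lossy version in [12, Theorem 1] asks instead that $U$ make the reconstructions $\hat Z_i$ independent, with $Z\leftrightarrow\hat Z\leftrightarrow U$.

The two notions are linked in [12, Lemma 1(ii)], for $n=2$, by the following observation. If the backward channel factorizes as

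$$P(z\mid\hat z)=\prod_iP(z_i\mid\hat z_i),\tag{2}$$

then every such $U$, and in particular $U=\hat Z$, also makes the sources independent. In [12], property (2) comes from tightness of the Shannon lower bound. Our sources are arbitrary, so we have to construct it.

## III. Lossy Reconstructions and Nonnegative Rank

### A. Definition

Let $y=(y_1,\dots,y_n)$ consist of $n$ blocks $y_i\in\{\pm1\}^m$. A vector $x\in[m]^n$ selects one bit from each block:
$$y_x=(y_{1,x_1},\dots,y_{n,x_n}).$$
For a function $f$ of $y$, with values in any Euclidean space, define the *subsampled function*
$$f_x(z)=E[f(y)\mid y_x=z],\qquad z\in\{\pm1\}^n.$$

Our reconstruction alphabet is $\{-1,0,1\}$, with backward channel $P(z_i\mid u_i)=(1+u_iz_i)/2$. The symbols $\pm1$ are copied, and the erasure symbol $0$ is replaced by a fair bit. Let $|u|$ be the number of nonzero entries of $u$. For $m\ge3$, define the reference distribution
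$$\nu(1)=\nu(-1)=1/m,\qquad\nu(0)=1-2/m.$$

**Definition 1.** A *reconstruction* of a function $g$ on $\{\pm1\}^n$ is a function $F\ge0$ on $\{-1,0,1\}^n$ such that

$$g(z)=E_{u\sim\nu^n}\Big[F(u)\prod_{i=1}^n(1+u_iz_i)\Big].\tag{3}$$

Its *cost* is $\|F\|^2=E_{\nu^n}F^2$.

If $2^{-n}g$ is the law of $Z$, then (3) says that $Z$ is obtained from $U\sim F\nu^n$ through the independent backward channels (2).

### B. Reconstruction of a Subsampled Source

**Theorem 1.** *Let $m\ge3$ and $f\ge0$. The functions $f_x$ have reconstructions $F_x$ with*
$$E_x\|F_x\|^2\le E_yf(y)^2.$$

*Remark 1.* Every nonnegative function has a reconstruction that erases nothing. The content of the theorem is the bound on the cost. Since $\nu$ erases with probability $1-2/m$, a reconstruction of small cost must erase most coordinates.

The proof reduces to a single letter. We state the reduction in a form that also serves Section IV.

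**Lemma 2.** *Let $\mathcal K_0,\dots,\mathcal K_n$ be convex cones in Euclidean spaces $\mathcal H_0,\dots,\mathcal H_n$. Let $D_i^{z}:\mathcal H_i\to\mathcal H_{i-1}$, $z=\pm1$, be linear maps. Suppose that whenever $A+B$ and $A-B$ lie in $\mathcal K_{i-1}$, there is $F\in\mathcal K_i$ with*

$$D_i^{z}F=A+zB\quad(z=\pm1),\qquad\|F\|^2\le\|A\|^2+m\|B\|^2.\tag{4}$$

*Then for every $\mathcal K_0$-valued function $f$ of $y$ there are $F_x\in\mathcal K_n$ with*
$$D_1^{z_1}\cdots D_n^{z_n}F_x=f_x(z)\quad\text{for all }x,z,\qquad E_x\|F_x\|^2\le E_y\|f(y)\|^2.$$

*Proof.* We define $F^{(i)}\in\mathcal K_i$, depending on $x_1,\dots,x_i$ and $y_{i+1},\dots,y_n$, starting from $F^{(0)}=f$. Fix $x_1,\dots,x_{i-1}$ and $y_{i+1},\dots,y_n$, so that $F^{(i-1)}$ is a function of the block $y_i$ alone. Put
$$A=E_{y_i}F^{(i-1)},\qquad B_j=E_{y_i}\big[y_{i,j}F^{(i-1)}\big]\quad(j\in[m]).$$
Then $A+zB_j=E_{y_i}[F^{(i-1)}\mid y_{i,j}=z]$, which lies in $\mathcal K_{i-1}$ by convexity. For $x_i=j$, let $F^{(i)}$ be an element given by (4) for the pair $(A,B_j)$. We have

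$$E_{x_i}\|F^{(i)}\|^2\overset{(a)}{\le}\|A\|^2+\sum_{j=1}^m\|B_j\|^2\overset{(b)}{\le}E_{y_i}\|F^{(i-1)}\|^2.\tag{5}$$

Here (a) is the average of (4) over $j$, and (b) is Bessel's inequality for the orthonormal functions $1,y_{i,1},\dots,y_{i,m}$. Averaging (5) over the remaining variables and chaining over $i$ gives the norm bound for $F_x=F^{(n)}$.

By construction,
$$D_i^{z_i}F^{(i)}=E_{y_i}\big[F^{(i-1)}\mid y_{i,x_i}=z_i\big].$$
The maps $D_i^z$ are linear and do not depend on $y$, so they commute with these averages. Applying this identity for $i=n,n-1,\dots,1$ gives $f_x(z)$. ∎

*Proof of Theorem 1.* Let $\mathcal H_i=L^2(\nu^i)$, with $\mathcal H_0=\mathbb R$, and let $\mathcal K_i$ be the cone of nonnegative functions. Put
$$(D_i^zF)(u_1,\dots,u_{i-1})=E_{u_i\sim\nu}\big[(1+u_iz)F(u_1,\dots,u_i)\big].$$
It suffices to verify (4) at each point $(u_1,\dots,u_{i-1})$. There $A$ and $B$ are numbers $a$ and $b$ with $|b|\le a$.

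Let $\theta=2/m$ and $w=\max(\theta a,|b|)$. The numbers
$$p_1=\frac{w+b}2,\qquad p_{-1}=\frac{w-b}2,\qquad p_0=a-w$$
are nonnegative. Set $F(u)=p_u/\nu(u)$. Then $E_\nu[(1+uz)F(u)]=a+zb$, and
$$E_\nu F^2=\frac{w^2+b^2}{\theta}+\frac{(a-w)^2}{1-\theta}\le\frac{\theta^2a^2+2b^2}{\theta}+(1-\theta)a^2=a^2+mb^2.$$
The inequality uses $w^2\le\theta^2a^2+b^2$ and $0\le a-w\le(1-\theta)a$. Lemma 2 completes the proof. ∎

The next corollary is not needed later, but it states the theorem in the language of Section II-C.

**Corollary 1.** *If $m\ge3$ and $Y$ has law $2^{-mn}f$, then $E_xC_W(Y_x)\le\log E f^2+3n/m$.*

*Proof.* Let $U\sim F_x\nu^n$ and let $Z$ be the output of the backward channels, so that $Z$ has the law of $Y_x$. Since $H(Z\mid U)=n-E|U|$, we have $C_W(Z)\le E|U|$. The variational formula for relative entropy and Jensen's inequality give
$$E|U|\le D(F_x\nu^n\,\|\,\nu^n)+\log E_{\nu^n}2^{|u|}\le\log\|F_x\|^2+n\log(1+2/m).$$
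Now average over $x$ and use concavity of the logarithm. ∎

Subsampling is essential here. The uniform distribution on $n$-bit strings of even parity has $\log Ef^2=1$. Its common information is $n-1$, because any product distribution supported on those strings is a point mass.

### C. Lower Bound on Nonnegative Rank

For $g:\{\pm1\}^n\to[0,1]$, define the *pattern matrix* $M_g^m(x,y)=g(y_x)$.

**Theorem 2.** *Suppose $\tilde Eg\le-\gamma<0$ for an SA pseudo-expectation of degree $d$, where $1\le d\le n$. If $m\ge44n/d$, then*
$$\mathrm{rank}_+(M_g^m)\ge\gamma\Big(\frac{md}{22n}\Big)^{d/2}.$$

*Proof.* Let $g(y_x)=\sum_{k=1}^ra_k(x)f_k(y)$ be a minimal nonnegative factorization. Scale it so that $\max_yf_k(y)=1$. Since $g\le1$, this forces $a_k\le1$.

Theorem 1 gives reconstructions $F_{k,x}$ of $(f_k)_x$ with $E_x\|F_{k,x}\|\le1$. Fix $x$ with $\sum_k\|F_{k,x}\|\le r$. Averaging the factorization over all $y$ with $y_x=z$ gives $g=\sum_ka_k(x)(f_k)_x$. Hence $F=\sum_ka_k(x)F_{k,x}$ is a reconstruction of $g$, with $\|F\|\le r$.

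Apply $\tilde E$ to (3). The pseudo-expectation of $\prod_i(1+u_iz_i)$ is nonnegative when $|u|\le d$, and by (1) it is always at least $-2^{|u|}$. The Cauchy–Schwarz inequality gives
$$\gamma\le E_{\nu^n}\big[F\,2^{|u|}\mathbf 1_{|u|>d}\big]\le r\Big(\sum_{j>d}\binom nj\Big(\frac8m\Big)^j\Big)^{1/2}.$$
Let $q=22n/(md)\le1/2$. Since $\binom nj\le(en/j)^j$ and $8e<22$, the sum is at most $\sum_{j>d}q^j\le q^d$. Thus $r\ge\gamma q^{-d/2}$. ∎

## IV. Semidefinite Extension

### A. Definition

We now let $f$ take values in the $r\times r$ PSD matrices. Each letter of the reconstruction will double the order of the matrix, and the backward channel becomes a compression to half the order. Put $\lambda=m^{1/4}$.

**Definition 2.** A *PSD reconstruction* of an $r\times r$ matrix-valued function $g$ on $\{\pm1\}^n$ is a PSD matrix $F$ of order $r2^n$, with $r\times r$ blocks $F[T,T']$ indexed by $T,T'\subseteq[n]$, such that

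$$g(z)=\sum_{T,T'}\lambda^{-|T|-|T'|}\chi_T(z)\chi_{T'}(z)\,F[T,T'].\tag{6}$$

Its *cost* is $\|F\|^2$.

For $r=1$, this writes $g$ as a sum of squares in which monomials of high degree are exponentially expensive.

### B. Reconstruction of a Subsampled Matrix-Valued Source

**Theorem 3.** *Let $m\ge1$ and let $f$ be PSD-valued. The functions $f_x$ have PSD reconstructions $F_x$ with*
$$E_x\|F_x\|^2\le E_y\|f(y)\|^2.$$

*Remark 2.* The one-letter inequality below does not depend on the order of the matrices. This matters because the order doubles at each step.

*Proof.* Let $\mathcal H_i$ be the space of symmetric matrices of order $r2^i$, with blocks indexed by subsets of $[i]$, and let $\mathcal K_i$ be its PSD cone. List first the subsets that do not contain $i$, and put
$$D_i^zF=V_z^{\mathsf T}FV_z,\qquad V_z=\begin{pmatrix}\mathrm{Id}\\ z\lambda^{-1}\mathrm{Id}\end{pmatrix}.$$
Then $D_1^{z_1}\cdots D_n^{z_n}F$ is the right side of (6). By Lemma 2, it remains to verify (4).

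Suppose $A\pm B\succeq0$. Define the symmetric matrices
$$P=\frac{(A+B)^{1/2}+(A-B)^{1/2}}2,\qquad Q=\frac{(A+B)^{1/2}-(A-B)^{1/2}}2.$$
For $z=\pm1$ we have $P+zQ\succeq0$ and $(P+zQ)^2=A+zB$. Therefore $P\succeq0$ and
$$A=P^2+Q^2,\qquad B=PQ+QP.$$
Let
$$W=\begin{pmatrix}P\\ \lambda Q\end{pmatrix},\qquad F=WW^{\mathsf T}\succeq0.$$
Since $V_z^{\mathsf T}W=P+zQ$, we have $D_i^zF=A+zB$.

To bound the cost, put $\tau=\mathrm{tr}(P^2Q^2)=\|PQ\|^2$. First,

$$\|B\|^2=2\tau+2\,\mathrm{tr}(PQPQ)=2\tau+2\|P^{1/2}QP^{1/2}\|^2\ge2\tau.\tag{7}$$

Next, let $(e_j)$ be an orthonormal eigenbasis of $Q$, with eigenvalues $q_j$. From $P\pm Q\succeq0$ we get $|q_j|\le e_j^{\mathsf T}Pe_j\le\|Pe_j\|$. Hence

$$\mathrm{tr}\,Q^4=\sum_jq_j^4\le\sum_jq_j^2\|Pe_j\|^2=\tau.\tag{8}$$

Finally, $\|WW^{\mathsf T}\|=\|W^{\mathsf T}W\|$, so
$$\begin{aligned}
\|F\|^2&=\mathrm{tr}\big[(P^2+\lambda^2Q^2)^2\big]\\
&=\|A\|^2+2(\sqrt m-1)\tau+(m-1)\,\mathrm{tr}\,Q^4\\
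&\overset{(a)}{\le}\|A\|^2+(m+2\sqrt m-3)\tau\\
&\overset{(b)}{\le}\|A\|^2+m\|B\|^2.
\end{aligned}$$
Here (a) uses (8), and (b) uses $2\sqrt m-3\le m$ and (7). This proves (4). ∎

### C. Lower Bound on PSD Rank

**Theorem 4.** *Let $g:\{\pm1\}^n\to[0,1]$. Suppose $\tilde Eg\le-\gamma<0$ for an SOS pseudo-expectation of degree $2t$, where $t\ge1$. If $m\ge120n^2/t^2$, then*
$$\mathrm{rank}_{\rm psd}(M_g^m)\ge\gamma\Big(\frac{mt^2}{30n^2}\Big)^{t/4}.$$

*Remark 3.* When $t=\Omega(n)$, a constant block length $m$ suffices. The form $m^{\Theta(t)}$ is the right one for large $m$. Indeed, if $g$ is a sum of squares of polynomials of degree at most $t'$, then the vector of the relevant monomials of $y$ gives $\mathrm{rank}_{\rm psd}(M_g^m)\le\sum_{j\le t'}\binom njm^j$.

*Proof.* Let $g(y_x)=\mathrm{tr}(C_xf(y))$ be a PSD factorization of minimal size $r$.

We first normalize it, by a variant of the rescaling in [19]. The matrix $\sum_yf(y)$ is nonsingular, since otherwise we could compress all factors to its range. Let $S$ maximize the determinant over the convex hull of the matrices $f(y)$. Replace $f(y)$ by $S^{-1/2}f(y)S^{-1/2}$ and $C_x$ by $S^{1/2}C_xS^{1/2}$. The maximizer is now the identity.

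Differentiating $\det((1-\eta)\mathrm{Id}+\eta f(y))$ at $\eta=0$ gives $\mathrm{tr}f(y)\le r$. Also, $\mathrm{tr}\,C_x$ is a convex combination of entries of $M_g^m$, so it is at most $1$. The Frobenius norm of a PSD matrix is at most its trace. Hence
$$\|f(y)\|\le r,\qquad\|C_x\|\le1.$$

By Theorem 3, for some $x$ the function $f_x$ has a PSD reconstruction $F$ with $\|F\|\le r$. Define
$$G[T,T']=\mathrm{tr}\big(C_xF[T,T']\big).$$
Writing $C_x$ as a sum of matrices $vv^{\mathsf T}$ shows that $G\succeq0$. The Cauchy–Schwarz inequality, applied to each block, gives $\|G\|\le\|C_x\|\|F\|\le r$.

Averaging the factorization over all $y$ with $y_x=z$ gives $g(z)=\mathrm{tr}(C_xf_x(z))$. By (6),

$$g(z)=\sum_{T,T'}\lambda^{-|T|-|T'|}G[T,T']\,\chi_T(z)\chi_{T'}(z).\tag{9}$$

Apply $\tilde E$ to (9). The terms with $|T|,|T'|\le t$ come from a principal submatrix of $G$. They form a sum of squares of polynomials of degree at most $t$, so their total contribution is nonnegative.

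Every other term has $|T|+|T'|>t$, and there are $\binom{2n}{j}$ pairs with $|T|+|T'|=j$. By (1) and the Cauchy–Schwarz inequality,
$$\gamma\le\|G\|\Big(\sum_{j>t}\binom{2n}jm^{-j/2}\Big)^{1/2}.$$
Let $q=\sqrt{30}\,n/(t\sqrt m)\le1/2$. Since $\binom{2n}j\le(2en/j)^j$ and $2e<\sqrt{30}$, the sum is at most $\sum_{j>t}q^j\le q^t$. Thus $r\ge\gamma q^{-t/2}$, as claimed. ∎

## V. Optimal Size of Relaxations

### A. Motivation

The simplex on all assignments is an exact relaxation of size $2^N$. A lower bound $2^{\Omega(N)}$ therefore determines the logarithm of the optimal size up to a constant factor. Theorems 2 and 4 reach this scale because, at linear degree, the pattern matrix involves only $mn=O(n)$ variables.

### B. Relating Size to Degree

**Theorem 5.** *Let $\mathcal I_0$ be an instance of Max-$\Pi$ on $n$ variables with $\mathrm{opt}(\mathcal I_0)\le s\le c\le1$, and let $\gamma>0$. Suppose a relaxation of size $r$ on $N\ge mn$ variables achieves $(c,s)$.*

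*(i) If $\tilde E\mathcal I_0\ge c+\gamma$ for an SOS pseudo-expectation of degree $2t$, and $m\ge120n^2/t^2$, then $r+1\ge\gamma2^{t/2}$.*

*(ii) If the relaxation is linear, $\tilde E\mathcal I_0\ge c+\gamma$ for an SA pseudo-expectation of degree $d\le n$, and $m\ge44n/d$, then $r+1\ge\gamma2^{d/2}$.*

*Remark 4.* The theorem also applies below linear degree. A constant gap at degree $n^a$, $0<a\le1$, gives size $2^{\Omega(N^{a/(3-2a)})}$ in case (i) and $2^{\Omega(N^{a/(2-a)})}$ in case (ii).

*Proof.* Arrange $mn$ of the variables in $n$ blocks, and consider only assignments that set the remaining variables to $1$. For each $x\in[m]^n$, the function $\mathcal I_x(y)=\mathcal I_0(y_x)$ is an instance of Max-$\Pi$ with optimum at most $s$. Hence $c-\ell_{\mathcal I_x}$ is nonnegative on $K$.

Its value at $v_y$ is $g(y_x)$, where $g=c-\mathcal I_0$ takes values in $[0,1]$ and has $\tilde Eg\le-\gamma$. By Lemma 1, $M_g^m$ has PSD rank at most $r+1$, and nonnegative rank at most $r+1$ if the relaxation is linear. Apply Theorem 4 or Theorem 2. ∎

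It follows that the hierarchies are optimal among all relaxations of subexponential size.

**Corollary 2.** *Let $s\le c<c'\le1$. If SDP relaxations of Max-$\Pi$ of size $2^{o(N)}$ achieve $(c,s)$, then SOS of degree $o(n)$ achieves $(c',s)$. The same holds for LP relaxations and SA.*

*Proof.* Suppose the least degree achieving $(c',s)$ is not $o(n)$. Then, for infinitely many $n$, some instance with optimum at most $s$ has pseudo-expectation above $c'$ at degree $\Omega(n)$. Theorem 5, with constant $m$ and $\gamma=c'-c$, gives size $2^{\Omega(N)}$ at $N=mn$. This is a contradiction. ∎

Conversely, either hierarchy at degree $o(N)$ is itself a relaxation of size $2^{o(N)}$.

### C. Constraint Satisfaction Problems

**Theorem 6.** *Let $\phi$ be pairwise uniform, and let $\epsilon>0$ satisfy $\alpha(\phi)+\epsilon\le1-\epsilon$. There is $\delta>0$ such that, for all large $N$, every LP or SDP relaxation of Max-$\phi$ on $N$ variables that achieves $(1-\epsilon,\alpha(\phi)+\epsilon)$ has size at least $2^{\delta N}$.*

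*Remark 5.* A relaxation has approximation ratio $\rho$ if $\mathrm{opt}(\mathcal I)\ge\rho\sup_K\ell_{\mathcal I}$ for all $\mathcal I$. If $\rho>\alpha(\phi)$, it achieves $(1-\epsilon,\alpha(\phi)+\epsilon)$ for small $\epsilon$. This gives the statement on Max-3SAT and Max-3XOR in the introduction.

*Proof.* Take $\beta$ from Fact 1. Put $m=\lceil120/\beta^2\rceil$ and $n=\lfloor N/m\rfloor$. Apply Theorem 5(i) to the instance of Fact 1, with $c=1-\epsilon$ and $\gamma=\epsilon$. This gives
$$r+1\ge\epsilon\,2^{\beta\lfloor N/m\rfloor/2}.$$
Any $\delta<\beta/(2m)$ therefore works. ∎

### D. Stable Set Polytopes

Let $\mathrm{STAB}(H)$ be the convex hull of the indicator vectors of the stable sets of a graph $H$.

**Theorem 7.** *(i) There is an explicit infinite family of bounded-degree graphs $H$ such that every linear or semidefinite lift of $\mathrm{STAB}(H)$ has size $2^{\Omega(|V(H)|)}$.*

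*(ii) For every constant $\kappa\ge1$, there is an infinite family of graphs $H$ for which the same bound holds for every convex set $K$ with $\mathrm{STAB}(H)\subseteq K\subseteq\kappa\,\mathrm{STAB}(H)$. The implied constant depends on $\kappa$.*

*Proof.* We use the conflict graph construction of [20]. Let $\mathcal I_0$ have $n$ variables and $L$ constraints of arity $k$. Let $J_j\subseteq[n]$ be the set of variables of constraint $j$.

The vertices of $H$ are the triples $(j,\xi,\sigma)$, where $\xi\in[m]^{J_j}$ and $\sigma\in\{\pm1\}^{J_j}$ satisfies constraint $j$. Such a vertex asserts that $y_{i,\xi_i}=\sigma_i$ for all $i\in J_j$. Two vertices are adjacent if they assert opposite values for some bit. There are at most $L(2m)^k$ vertices.

For each $y$, the set $S_y$ of vertices whose assertions hold is stable. For each $x$, let $V_x$ be the set of vertices $(j,\xi,\sigma)$ with $\xi=x|_{J_j}$. Then
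$$|S_y\cap V_x|=L\,\mathcal I_0(y_x).$$
A stable subset of $V_x$ contains at most one vertex for each $j$, and its assertions extend to an assignment of $\mathcal I_0$. Its size is therefore at most $L\,\mathrm{opt}(\mathcal I_0)$.

Suppose $\mathrm{STAB}(H)\subseteq K\subseteq\kappa\,\mathrm{STAB}(H)$ and $\kappa\,\mathrm{opt}(\mathcal I_0)\le c\le1$. The affine function
$$\omega\mapsto c-\frac1L\sum_{v\in V_x}\omega_v$$
is nonnegative on $K$, and equals $c-\mathcal I_0(y_x)$ at the indicator vector of $S_y$.

Suppose also that $\tilde E\mathcal I_0=1$ for an SOS pseudo-expectation of degree $2t$, and that $m\ge120n^2/t^2$. By Lemma 1 and Theorem 4, every lift of $K$ of size $r$ satisfies

$$r+1\ge(1-c)\,2^{t/2}.\tag{10}$$

For (i), take the explicit parity instances of Appendix B. They have $L=\Theta(n)$, $t=\Omega(n)$ and optimum at most $1-1/L$. Use $\kappa=1$, $c=1-1/L$ and constant $m$. Then $|V(H)|=O(n)$, and (10) gives $r\ge2^{\Omega(n)}$. Each variable occurs in two constraints, so the degree of $H$ is at most $(k+1)(2m)^k$.

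For (ii), let $k=2^b-1$. Let $\phi$ accept exactly the strings $(\chi_T(w))_{\emptyset\ne T\subseteq[b]}$ with $w\in\{\pm1\}^b$. It is pairwise uniform, with $\alpha(\phi)=(k+1)/2^k$. Choose $b$ so that $\alpha(\phi)\le1/(4\kappa)$, and apply Fact 1 with $\epsilon=1/(4\kappa)$. We may then take $c=1/2$ and constant $m$. Again $|V(H)|=O(n)$, and (10) gives $r\ge2^{\Omega(n)}$. ∎

## VI. Conclusion

We showed that a subsampled source has an exact reconstruction with independent backward channels, at an average cost no larger than the second moment of the original source. The statement holds for scalar and for PSD-valued sources. It gives lower bounds $2^{\Omega(N)}$ for LP and SDP relaxations that beat a random assignment on any pairwise uniform predicate, and for lifts of stable set polytopes.

The constants in these exponents are small, and we have not determined their best values. We also leave open whether the block lengths $O(n/d)$ and $O(n^2/t^2)$ can be reduced when the degree is sublinear.

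## Appendix A: Proof of Lemma 1

Pull each $\ell_x$ back to the lift, and choose a preimage $X_y$ of each $v_y$.

For a linear lift, the affine form of Farkas' lemma writes $\ell_x$, on the lift, as a nonnegative combination of the $r$ slacks and the constant $1$. Evaluating at $X_y$ gives a nonnegative factorization of size $r+1$.

For a semidefinite lift, the range of every feasible matrix lies in the range of a relative interior point. After restricting to that subspace, we may assume that some feasible matrix is positive definite. Strong duality then holds with dual attainment. It gives $C_x\succeq0$ and $\mu_x\ge0$ such that $\ell_x(X)=\mathrm{tr}(C_xX)+\mu_x$ for all feasible $X$. The matrices $C_x\oplus\mu_x$ and $X_y\oplus1$ form the required factorization. ∎

## Appendix B: Explicit Parity Instances

We recall Grigoriev's construction [7], with the positivity argument of [8]. Take an explicit family of simple $k$-regular expanders, with $k$ constant [21]. A graph in the family has $L$ vertices and $n=kL/2$ edges. For a constant $h>0$, the edge boundary satisfies $|\partial S|\ge h|S|$ whenever $|S|\le L/2$.

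Place a variable on each edge. Choose signs $b_v$ with $\prod_vb_v=-1$, and write $b_S=\prod_{v\in S}b_v$. The instance $\mathcal I_0$ has one constraint $\chi_{\partial\{v\}}(z)=b_v$ for each vertex. The product of all the left sides is $1$, so $\mathrm{opt}(\mathcal I_0)\le1-1/L$.

Let $t=\lfloor hL/9\rfloor$, and take $L$ large enough that $2t\ge k$. Suppose $|T|\le2t$ and $T$ is an edge boundary. Since the graph is connected, exactly two vertex sets have boundary $T$, and they are complementary. By expansion, the smaller one, $S(T)$, has fewer than $L/4$ vertices. Put $\tilde E\chi_T=b_{S(T)}$ for such $T$, and $\tilde E\chi_T=0$ otherwise. Then $\tilde E1=1$ and $\tilde E\mathcal I_0=1$.

It remains to check positivity. For edge sets of size at most $t$, write $T\sim T'$ if $T\triangle T'$ is a boundary. This is an equivalence relation, and $\tilde E[\chi_T\chi_{T'}]=0$ for inequivalent sets.

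Fix a representative $T_0$ of a class. For $T,T'$ in that class, the set $S(T\triangle T_0)\,\triangle\,S(T'\triangle T_0)$ has boundary $T\triangle T'$ and fewer than $L/2$ vertices. It therefore equals $S(T\triangle T')$, and
$$\tilde E[\chi_T\chi_{T'}]=b_{S(T\triangle T_0)}\,b_{S(T'\triangle T_0)}.$$
The moment matrix is thus a direct sum of PSD matrices of rank one. Hence $\tilde E$ is an SOS pseudo-expectation of degree $2t$. ∎
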